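\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=450pt,totalheight=650pt]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gt}{\widetilde{\gamma}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Maximal and singular Radon transforms at $p=1$:\\ real analytic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\gamma_t(x)$ be real analytic near the origin of $\R^N\times\R^n$, with $\gamma_0(x)\equiv x$. Stein and Street proved that
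\[
\sM f(x)=\psi(x)\sup_{0<\delta_1,\ldots,\delta_N\le1}\int_{|t|<a}|f(\gamma_{\delta_1t_1,\ldots,\delta_Nt_N}(x))|\,dt
\]
is bounded on $L^p$ for $p>1$. We decide the case $p=1$ for every $\gamma$: the operator $\sM$ is of weak type $(1,1)$ if and only if $\gamma$ moves points along the orbits of a single vector field. In all other cases, no Orlicz estimate better than weak type $L\log\log L$ holds. In particular, the maximal function along the parabola is not of weak type $(1,1)$, and the theorem of Seeger, Tao, and Wright is sharp. The same is true of the Hilbert transform. We prove the matching $L\log\log L$ estimate for translates of any real analytic curve in any dimension, and we show that every real analytic family of plane curves differentiates $L\log\log L$.
\end{abstract}

\section{Introduction}
Our subject is the behavior near $L^1$ of the operator
\begin{equation}\label{EqnM}
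\sM f(x)=\psi(x)\sup_{\delta\in(0,1]^N}\int_{|t|<a}|f(\gamma_{\delta t}(x))|\,dt,\qquad \delta t=(\delta_1t_1,\ldots,\delta_Nt_N).
\end{equation}
Here $\gamma_t(x)\in\R^n$ is real analytic near $(0,0)\in\R^N\times\R^n$, and $\gamma_0(x)\equiv x$. The function $\psi\in C_0^\infty(\R^n)$ is nonnegative and not identically zero. Throughout, $a>0$ is small and $\psi$ is supported close to $0$, depending on $\gamma$.

Stein and Street \cite[Theorem 5.1]{SS} showed that $\sM$ is bounded on $L^p$ for $1<p\le\infty$, whatever $\gamma$ may be. The two simplest examples are $\gamma_t(x)=x+t$ on $\R$ and $\gamma_t(x)=x+(t,t^2)$ on $\R^2$. The first gives the Hardy--Littlewood maximal function, which is of weak type $(1,1)$. Whether the second is of weak type $(1,1)$ is a well-known problem, going back to the work surveyed in \cite{SW}.

We show that it is not. More generally, $\sM$ is of weak type $(1,1)$ exactly when
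\[
\gamma_t(x)=e^{\tau(t,x)Z}x
\]
for a real analytic vector field $Z$ and a real analytic scalar function $\tau$. The number of parameters is arbitrary, and $Z$ may have zeros. For every other $\gamma$ there is a loss of at least a double logarithm.

For curves ($N=1$) we also prove estimates which lose exactly a double logarithm. These cover all translation invariant $\gamma$ in all dimensions, and all $\gamma$ in the plane away from a proper analytic subset. We do not find the optimal Orlicz class for every $\gamma$; see Section \ref{SecClosing}.

The lower bounds come from a Kakeya-type set whose projections have sizes that we may prescribe as a function of the direction. The $L\log\log L$ bounds come from a substitute for the Calder\'on--Zygmund decomposition, in which mass is moved along the curves instead of being averaged over cubes.

\section{A model case: the parabola}\label{SecModel}
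The counterexample is easiest to see for
\[
Mf(x)=\sup_{0<r\le1}\frac1r\int_0^r|f(x+(t,t^2))|\,dt.
\]
A very small set sees the parabola as a line of slope $2t$, and the average gives this line the weight $1/t$. We therefore want a set whose intersections with lines of slope $\theta$ typically have length proportional to $\theta$, so that many scales contribute at the same height. For $E\subset\R^2$ write
\[
X_E(\theta,u)=|\{v\in\R:(v,u+\theta v)\in E\}|.
\]

\begin{prop}\label{PropProj}
Let $I_1,\ldots,I_J\subset[-1,1]$ be closed intervals with disjoint interiors, and let $m_j\ge1/|I_j|$ be integers. Put $m=\sum m_j$ and $\rho=8^{-m}$. There is a Borel set $E\subset[0,1]\times[-2,2]$, whose closed $\rho$-neighborhood $E^*$ has measure at most $C\rho$, such that for each $j$
\begin{equation}\label{EqnProj}
\Big|\Big\{(\theta,u)\in I_j\times\R:X_E(\theta,u)\ge c\rho\frac{m_j}{|I_j|}\Big\}\Big|\ge c\frac{|I_j|^2}{m_j}.
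\end{equation}
The constants $c,C>0$ are absolute.
\end{prop}

The proof is in Section \ref{SecProj}. Apply the proposition with $I_j=[2^{-j},2^{1-j}]$ and $m_j=2^{3J-2j}$, so that $m\le8^J$, and let $A=\rho E^*$. If $x=-(t_0,t_0^2)+(0,\rho u)$ and $t=t_0+\rho v$, then
\[
x+(t,t^2)=\rho\,(v,\,u+2t_0v+\rho v^2).
\]
This point lies in $A$ whenever $(v,u+2t_0v)\in E$. Thus $M\one_A(x)\ge2^{j-1}\rho X_E(2t_0,u)$ for $2t_0\in I_j$. The map $(t_0,u)\mapsto x$ is injective with Jacobian $\rho$. By \eqref{EqnProj}, $M\one_A$ exceeds a number $\lambda\approx\rho^28^J$ on $J$ essentially disjoint sets, each of measure $\gtrsim\rho8^{-J}$. Since $|A|\lesssim\rho^3$,
\[
|\{M\one_A>\lambda\}|\gtrsim J\frac{|A|}{\lambda}\gtrsim\frac{|A|}\lambda\log\log\frac1\lambda .
\]
Letting $J\to\infty$, we see that $M$ is not even of restricted weak type $(1,1)$.

\section{One-dimensional families}
Define vector fields, depending on $t$, by
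\[
V_i(t,y)=(\partial_{t_i}\gamma_t)(\gamma_t^{-1}(y)),\qquad 1\le i\le N.
\]
Let $V$ be the $n\times N$ matrix with these columns. The \emph{rank} of $\gamma$ is the maximal rank of $V$ near the origin.

\begin{defn}
We call $\gamma$ \emph{one-dimensional} if $V_i(t,y)\wedge V_l(t',y)=0$ for all $i,l$ and all small $t,t',y$.
\end{defn}

The parabola has rank one, but it is not one-dimensional. More generally, $x+\Gamma(t)$ is one-dimensional exactly when the image of $\Gamma$ lies in a line. We write $e^{\sigma Z}x$ for the flow of a vector field $Z$ at time $\sigma$.

\begin{lemma}\label{LemOneDim}
The family $\gamma$ is one-dimensional if and only if $\gamma_t(x)=e^{\tau(t,x)Z}x$ for real analytic germs $Z$ and $\tau$ with $\tau(0,x)\equiv0$.
\end{lemma}
\begin{proof}
If $\gamma$ has this form, each $V_i$ is a multiple of $Z$. Conversely, let $\gamma$ be one-dimensional; we may assume $V\not\equiv0$. Rings of real analytic germs are unique factorization domains. Take a nonzero Taylor coefficient in $t$ of some $V_i$, divide it by the greatest common divisor of its components, and call the result $Z(y)$. The components of $Z$ remain coprime as germs in $(t,y)$, as one sees by setting $t=0$ in a common divisor.

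Since $V_i\wedge Z=0$, we have $V_i=a_iZ$ with $a_i$ in the field of fractions. The reduced denominator of $a_i$ divides every component of $Z$, so $a_i$ is analytic. Now take $\tau(t,x)=\int_0^1\sum_it_ia_i(rt,\gamma_{rt}(x))\,dr$.
\end{proof}

\section{Results}
By a \emph{Young function} we mean a continuous $\Phi:[0,\infty)\to[0,\infty)$ such that $\Phi(r)/r$ is nondecreasing. An operator $T$ is of \emph{weak type $\Phi$} if
\[
|\{|Tf|>\lambda\}|\le\int\Phi(C|f|/\lambda)
\]
for all $\lambda>0$ and all bounded, compactly supported $f$. For maximal operators this extends to all measurable $f$ by monotone convergence. \emph{Weak type $L\log\log L$} refers to $\Phi_0(r)=r\log\log(e^2+r)$.

\begin{thm}\label{ThmMain}
Let $\gamma$ be as in \eqref{EqnM}, with $N$ and $n$ arbitrary.
\begin{itemize}
\item[(a)] If $\gamma$ is one-dimensional, then $\sM$ is of weak type $(1,1)$.
\item[(b)] If $\gamma$ is not one-dimensional and $\sM$ is of weak type $\Phi$, then $\Phi(r)\gtrsim r\log\log r$ for all large $r$. If $\gamma$ has rank $k\ge2$, then in fact $\Phi(r)\gtrsim r(\log r)^{k-1}$.
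\end{itemize}
In particular, $\sM$ is of weak type $(1,1)$ if and only if $\gamma$ is one-dimensional.
\end{thm}

\begin{thm}\label{ThmUpper}
Let $N=1$. Then $\sM$ is of weak type $L\log\log L$ in each of the following cases:
\begin{itemize}
\item[(a)] $\gamma_t(x)=x+\Gamma(t)$, with $n$ arbitrary;
\item[(b)] $n=2$, and $\supp\psi$ avoids a certain proper analytic subset, which depends only on $\gamma$.
\end{itemize}
\end{thm}

By Theorem \ref{ThmMain}, these estimates are optimal unless $\gamma$ is one-dimensional. The basic singular Radon transform has the same endpoint. For a real analytic germ $\Gamma:\R\to\R^n$ with $\Gamma(0)=0$, let
\[
\sH f(x)=\mathrm{p.v.}\int_{|t|<a}f(x+\Gamma(t))\,\frac{dt}t.
\]

\begin{thm}\label{ThmHilbert}
The operator $\sH$ is of weak type $L\log\log L$. If $\Gamma'(0)\ne0$, the image of $\Gamma$ does not lie in a line, and $\sH$ is of weak type $\Phi$, then $\Phi(r)\gtrsim r\log\log r$ for all large $r$.
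\end{thm}

\begin{cor}\label{CorDiff}
Let $N=1$.
\begin{itemize}
\item[(a)] Suppose $n=2$ or $\gamma_t(x)=x+\Gamma(t)$. If $\Phi_0(|f|)$ is locally integrable, then for almost every $x$ near $0$,
\[
\lim_{r\to0}\frac1{2r}\int_{-r}^rf(\gamma_t(x))\,dt=f(x).
\]
\item[(b)] Suppose $\gamma_t(x)=x+\Gamma(t)$, where the image of $\Gamma$ does not lie in a line. Let $\Phi$ be a Young function with $\Phi(r)=o(r\log\log r)$ as $r\to\infty$. There is an $f\ge0$ with $\int\Phi(f)<\infty$ for which these averages have upper limit $+\infty$ almost everywhere in $[-1,1]^n$.
\end{itemize}
\end{cor}

\section{Earlier work}
The $L^p$ theory of \cite{SS} builds on Christ, Nagel, Stein, and Wainger \cite{CNSW}. It contains Bourgain's theorem \cite{Bo} on $\gamma_t(x)=x+tv(x)$, where $v$ is a real analytic vector field in the plane. Corollary \ref{CorDiff} extends the resulting differentiation theorem from $L^p$ to $L\log\log L$. Zhang \cite{Zh} later proved the necessity of the condition which \cite{SS} imposes on multi-parameter singular integrals. All of these results concern $p>1$.

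Near $L^1$, Christ and Stein \cite{CS} obtained $L\log L$ estimates for homogeneous curves. Christ \cite{Ch} proved that the parabolic maximal function maps the parabolic Hardy space to $L^{1,\infty}$. The work closest to ours is that of Seeger, Tao, and Wright \cite{STW}, who proved weak type $L\log\log L$ for maximal functions and singular integrals built from dilates of a curved hypersurface. For the parabola, the upper bounds in Theorems \ref{ThmUpper} and \ref{ThmHilbert} are theirs. To our knowledge the double logarithmic lower bounds are new, as are the upper bounds for curves of higher codimension and for variable curves.

Seeger and Wright \cite{SeW} deduced $H^1\to L^{1,\infty}$ estimates from sharp $L^p$ Sobolev regularity. We take from them the idea of using such a hypothesis. For curves in all dimensions, the required regularity is a theorem of Ko, Lee, and Oh \cite{KLO}. It follows work of Pramanik and Seeger in $\R^3$, and of Beltran, Guo, Hickman, and Seeger in $\R^4$.

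Weak type $(1,1)$ estimates for polynomial averages on the line are due to Carbery, Ricci, and Wright \cite{CRW1,CRW2}; these are the precursors of Theorem \ref{ThmMain}(a). In the negative direction, the recent papers \cite{CHW,FWZ,Zhou} show that Fourier decay of a measure does not by itself make its lacunary maximal function of weak type $(1,1)$. There the measure is constructed for the purpose, whereas here it is given.

The set in Proposition \ref{PropProj} is a version, with unevenly spaced slopes, of the digit construction of Kakeya sets in Sawyer \cite{Sa} and Keich \cite{Ke}. Its $L^2$ estimate follows C\'ordoba \cite{Co}. The decomposition in Section \ref{SecGeneral} was suggested by the use of partial balayage for weak type estimates; see Spector and Stockdale \cite{SpSt}.

\section{Sets with prescribed projections (Proposition \ref{PropProj})}\label{SecProj}
Divide each $I_j$ into $m_j$ intervals of length $\eta_j=|I_j|/m_j$, and note that $\eta_j\ge m_j^{-2}\ge4^{-m}$. Let $\theta_1<\cdots<\theta_m$ be the left endpoints of all these intervals, and put $\theta_k=1$ for $k>m$. Set
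\[
\omega_k=\sum_{i\ge1}2^{-i}(\theta_{k+i}-\theta_k).
\]
By telescoping, $\sum_k\omega_k\le\sum_i2^{-i}\cdot2i=4$. For $v\in[0,1)$ with binary expansion $v=\sum\epsilon_k2^{-k}$, define $h(v)=\sum\epsilon_k2^{-k}\theta_k$. Let
\[
E=\{(v,w):0\le v<1,\ |w-h(v)|\le\rho\}.
\]
This is a union of $2^m$ parallelograms of slope $1$, width $2^{-m}$, and height $2\rho$. Hence $|E|=2\rho$ and $|E^*|\le C\rho$.

Put $G=X_E/(2\rho)$, so that $\int G(\theta,u)\,du=1$. Fix $j$, and let $I_j'$ be the middle third of $I_j$. We claim that
\begin{gather}
|\{u:G(\theta,u)\ne0\}|\le C\eta_j\quad\text{for }\theta\in I_j',\label{EqnSupport}\\
\int_{I_j'}\int G(\theta,u)^2\,du\,d\theta\le Cm_j.\label{EqnLtwo}
\end{gather}
Granting this, let $S$ be the subset of $I'_j\times\R$ where $G\ge1/(2C\eta_j)$. By \eqref{EqnSupport}, $\iint_SG\ge|I_j|/6$. The Cauchy--Schwarz inequality and \eqref{EqnLtwo} then give $|S|\gtrsim|I_j|^2/m_j$, which is \eqref{EqnProj}.

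To prove \eqref{EqnSupport}, choose $k$ so that $[\theta_k,\theta_k+\eta_j)$ is the subinterval of $I_j$ containing $\theta$. Then $\theta_{k+i}=\theta_k+i\eta_j$ for $i<m_j/3$. Therefore
\[
\omega_k\le2\eta_j+4\cdot2^{-m_j/3}\lesssim\eta_j.
\]
In the series $h(v)-\theta v=\sum_l\epsilon_l2^{-l}(\theta_l-\theta)$, the sum of the first $k$ terms takes at most $2^k$ values. The remaining terms add up to at most $2^{-k}(\omega_k+\eta_j)$ in absolute value. Since $\rho\le2^{-k}\eta_j$, the support of $G(\theta,\cdot)$ is covered by $2^k$ intervals of length $O(2^{-k}\eta_j)$. This proves \eqref{EqnSupport}.

Expanding the square bounds the left side of \eqref{EqnLtwo} by
\[
\frac1{2\rho}\int_0^1\!\!\int_0^1\big|\{\theta\in I_j':|h(v)-h(v')-\theta(v-v')|\le2\rho\}\big|\,dv\,dv'.
\]
Pairs with $|v-v'|\le12\rho/|I_j|$ contribute at most $4$. For the other pairs the integrand is at most $4\rho/|v-v'|$. It vanishes unless the slope $(h(v)-h(v'))/(v-v')$ is within $|I_j|/6$ of $I_j'$; call such pairs \emph{relevant}.

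Let $D_k$ be the set of pairs whose binary expansions first differ in the $k$th place. Such a pair lies in opposite halves of one of $2^{k-1}$ dyadic intervals, so
\begin{equation}\label{EqnPairs}
\iint_{D_k\cap\{|v-v'|\le r\}}\frac{dv\,dv'}{|v-v'|}\le2^kr.
\end{equation}
There are at most $m_j$ indices $k$ with $\theta_k$ in the interior of $I_j$. By \eqref{EqnPairs} with $r=2^{1-k}$, each contributes $O(1)$.

For any other $k$, the slope of a relevant pair differs from $\theta_k$ by at least $|I_j|/6$. On $D_k$ we also have
\[
|h(v)-h(v')-\theta_k(v-v')|\le2^{-k}\omega_k.
\]
So relevant pairs in $D_k$ satisfy $|v-v'|\le6\cdot2^{-k}\omega_k/|I_j|$. By \eqref{EqnPairs}, these indices together contribute $\lesssim\sum_k\omega_k/|I_j|\lesssim m_j$. This proves \eqref{EqnLtwo}, and with it Proposition \ref{PropProj}. \qed

\section{When $\gamma$ is not one-dimensional}\label{SecLower}
In this section $\gamma$ has rank $k$ and is not one-dimensional. Constants may depend on $\gamma$, $\psi$, and $a$, but not on the large parameter $L$.

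\begin{prop}\label{PropLower}
For every large $L$ there are a compact set $A$ of positive measure and a number $\lambda>0$ such that
\begin{equation}\label{EqnLower}
|\{\sM\one_A>\lambda\}|\gtrsim L^{\max(1,k-1)}|A|/\lambda.
\end{equation}
Here $\lambda\ge\exp(-e^{CL})$ if $k=1$, and $\lambda\ge e^{-CL}$ if $k\ge2$. The estimate uses only dilations $\delta=o(1)$, and only points within $o(1)$ of a fixed point $y$, as $L\to\infty$.
\end{prop}

If $\sM$ is of weak type $\Phi$, then \eqref{EqnLower} gives $\lambda\Phi(C/\lambda)\gtrsim L^{\max(1,k-1)}$. Since $\Phi(r)/r$ is nondecreasing, Theorem \ref{ThmMain}(b) follows.

\subsection{Reduction to a linear problem}
Fix $y$ with $\psi(y)>0$, such that $V(\cdot,y)$ has maximal rank $k$ and the vectors $V_i(t,y)$ do not all lie in one line. This is possible because the last two conditions fail only on a set of measure zero.

We use the coordinates $t_i=e^{-s_i}$ and write $\gt_s=\gamma_t$. Then $\partial_s\gt_s(x)=U(s,\gt_s(x))$, where $U$ has columns $-t_iV_i$. Fix $w\in(0,\infty)^N$ with rationally independent entries. For small $\kappa>0$ let
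\[
Q_L=\{s:|s-Lw|_\infty<2\kappa L\},\qquad Q_L'=\{s:|s-Lw|_\infty\le\kappa L\}.
\]

If $F=\sum c_\alpha t^\alpha$ is a nonzero analytic germ, exactly one of its exponents $\alpha$ minimizes $w\cdot\alpha$. Its other exponents satisfy $w\cdot(\alpha'-\alpha)\ge c(1+|\alpha'|)$. Hence, if $\kappa$ is small,
\begin{equation}\label{EqnMonomial}
F=c_\alpha e^{-\alpha\cdot s}(1+o(1))\quad\text{uniformly on }Q_L\text{ as }L\to\infty.
\end{equation}
Apply this to the nonzero $k\times k$ minors of $U(s,y)$, and select a minor whose leading exponent $\beta$ minimizes $w\cdot\beta$. After permuting coordinates, it is the determinant of the upper left $k\times k$ block $U_0$. For $\kappa$ small and $C_0$ large, we obtain
\begin{equation}\label{EqnMinors}
|\det U_0(s,z)|\approx e^{-\beta\cdot s},\qquad\text{every }k\times k\text{ minor of }U(s,z)\text{ is }O(e^{-\beta\cdot s}),
\end{equation}
for $s\in Q_L$ and $z$ in the open ball $B_L=B(y,e^{-C_0L})$.

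Write $s=(s',s'')\in\R^k\times\R^{N-k}$. The next lemma allows us to freeze $s''$.

\begin{lemma}\label{LemSlice}
Let $f\ge0$ vanish outside $B_L$, and let $s\in Q_L'$. For $x$ close to $y$,
\begin{equation}\label{EqnSlice}
\int_{|\sigma'-s'|<1}f(\gt_{\sigma',s''}(x))\,d\sigma'\lesssim\sM f(x).
\end{equation}
\end{lemma}
\begin{proof}
On the open set $O=\{\sigma\in Q_L:\gt_\sigma(x)\in B_L\}$, the map $\sigma\mapsto\gt_\sigma(x)$ has rank exactly $k$. For each $i>k$ it is annihilated by a unique vector field of the form $Y_i=\partial_{\sigma_i}+\sum_{l\le k}b_{il}\partial_{\sigma_l}$. By Cramer's rule and \eqref{EqnMinors}, $b_{il}=O(1)$.

Let $\xi\in\R^{N-k}$ with $|\xi|\le1$, and flow along $\sum\xi_iY_i$ from a point $(\sigma',s'')\in O$ with $|\sigma'-s'|<1$. The flow preserves $\gt_\sigma(x)$ and has bounded speed, so it exists up to time $1$. It defines an injective map $\sigma'\mapsto\widetilde\sigma'$ with
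\[
\gt_{\widetilde\sigma',s''+\xi}(x)=\gt_{\sigma',s''}(x).
\]
Differentiating the first $k$ components shows that the Jacobian of this map is a quotient of two values of $\det U_0$. By \eqref{EqnMinors} it is $\approx1$.

Changing variables and integrating in $\xi$, we bound the left side of \eqref{EqnSlice} by $C\int_{|\sigma-s|\le C}f(\gt_\sigma(x))\,d\sigma$. This is $\lesssim\sM f(x)$, as one sees by taking $\delta_i=C'e^{-s_i}$ in \eqref{EqnM}.
\end{proof}

From now on $s''=Lw''$. Let $U'$ consist of the first $k$ columns of $U$, and put
\[
R(s)=U'(s,y)U_0(s,y)^{-1}.
\]
The top block of this $n\times k$ matrix is the identity. By Cramer's rule, $R$ is bounded on $Q_L$.

\begin{lemma}\label{LemLinear}
Let $E$ be a Borel subset of a fixed ball in $\R^n$, let $0<\rho\le1$, and let $E^*$ be the closed $\rho$-neighborhood of $E$. Put $\epsilon=\rho e^{-C_1L}$, with $C_1$ a large constant, and $A=y+\epsilon E^*$. Let $\mu>0$, and let $S$ be a Borel set of pairs $(s',u)\in\R^k\times\R^{n-k}$ for which $s\in Q_L'$ and
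\[
e^{\beta\cdot s}\,\big|\{v\in\R^k:|v|\le1,\ (0,u)+R(s)v\in E\}\big|\ge\mu.
\]
Then, with $\lambda=c\epsilon^k\mu$,
\[
|\{\sM\one_A>\lambda\}|\gtrsim\epsilon^{n-k}\int_Se^{-\beta\cdot s}\,ds'\,du.
\]
\end{lemma}
\begin{proof}
Note that $u=O(1)$ on $S$, and that $A\subset B_L$. For $(s',u)\in S$ let
\[
x=\Xi(s',u)=\gt_s^{-1}(y+\epsilon(0,u)).
\]
Put $\sigma'=s'+\epsilon U_0(s,y)^{-1}v$ with $|v|\le1$. Since $\|U_0^{-1}\|\le e^{CL}$, Taylor's theorem gives
\[
\gt_{\sigma',s''}(x)=y+\epsilon\big[(0,u)+R(s)v+O(\epsilon e^{2CL})\big].
\]
For $C_1$ large, the error is less than $\rho$ and $|\sigma'-s'|<1$. Also $d\sigma'\approx\epsilon^ke^{\beta\cdot s}dv$. So for $f=\one_A$ the left side of \eqref{EqnSlice} is $\gtrsim\epsilon^k\mu$. Hence $\sM\one_A>\lambda$ on $\Xi(S)$.

We have $\partial_{s'}\gt_s^{-1}(z)=-(D_z\gt_s^{-1})U'(s,z)$, and therefore $|\det D\Xi|\approx\epsilon^{n-k}e^{-\beta\cdot s}$. By the area formula, it remains to show that $\Xi$ has bounded multiplicity on $S$. Distinct preimages of $x$ give distinct solutions $t'$ of the $k$ equations
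\[
(\gamma_{t',t''}(x))_l=y_l,\qquad 1\le l\le k.
\]
These solutions are isolated, by \eqref{EqnMinors}. Gabrielov's theorem states that the fibers of a compact semianalytic set under a coordinate projection have a uniformly bounded number of connected components; see \cite[Theorem 3.14]{BM}. So the number of isolated solutions is bounded independently of $(t'',x)$.
\end{proof}

\subsection{Proof of Proposition \ref{PropLower}}
Suppose first that $k\ge2$. Let $E$ be a large ball, let $\rho=1$, and take
\[
S=\{(s',u):s\in Q_L',\ |\beta\cdot(s-Lw)|\le1,\ |u|\le1\}.
\]
Then $|S|\gtrsim L^{k-1}$. Lemma \ref{LemLinear} applies with $\mu\approx e^{L\beta\cdot w}$ and gives
\[
\lambda|\{\sM\one_A>\lambda\}|\gtrsim L^{k-1}\epsilon^n\approx L^{k-1}|A|,\qquad\lambda\ge e^{-CL}.
\]

Now let $k=1$. Then $R=(1,r_2,\ldots,r_n)$ is the vector $V_1(t,y)$ divided by its first component. We claim that $\partial_{t_1}R\not\equiv0$ as a function of $t\in\R^N$. Equality of the mixed partial derivatives of $\gamma$ says that
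\[
\partial_{t_1}V_i+(D_yV_i)V_1=\partial_{t_i}V_1+(D_yV_1)V_i.
\]
Near a point where $V_1\ne0$ we can write $V_i=c_iV_1$, and the identity becomes $\partial_{t_i}V_1\equiv c_i\partial_{t_1}V_1$ modulo $V_1$. So if $\partial_{t_1}R$ vanished identically, $R$ would be locally constant in $t$. By analyticity all the $V_i(t,y)$ would then lie in one line, contrary to the choice of $y$. This proves the claim.

After permuting and rescaling $x_2,\ldots,x_n$, we may assume that $\theta=r_2$ satisfies $\partial_{s_1}\theta\not\equiv0$, and that $|\theta|\le1$ on $Q_L$. The function $\partial_{s_1}\theta$ is a quotient of nonzero analytic germs in $t$. Decreasing $\kappa$ if necessary, we apply \eqref{EqnMonomial} to both. Thus on $Q_L$ the function $\partial_{s_1}\theta$ has constant sign and modulus at least $e^{-CL}$, and it varies by a bounded factor over unit distances.

For $1\le j\le J=\lfloor\kappa L\rfloor$, let
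\[
T_j=[Lw_1+j-1,\,Lw_1+j],\qquad I_j=\theta(T_j\times\{Lw''\}).
\]
The intervals $I_j$ have disjoint interiors, and $|\partial_{s_1}\theta|\approx|I_j|\ge e^{-CL}$ on $T_j$. Choose $\ell_j\in[e^{-CL},1]$ with $e^{-\beta\cdot s}\approx\ell_j$ on $T_j$. Take $\Lambda=e^{C_2L}$ so large that $\Lambda\ell_j|I_j|^2\ge2$ for all $j$, and set
\[
m_j=\lceil\Lambda\ell_j|I_j|\rceil.
\]
Then $m_j\approx\Lambda\ell_j|I_j|$, $m_j\ge1/|I_j|$, and $m\le e^{CL}$. Proposition \ref{PropProj} gives a plane set $E_2$, with $\rho=8^{-m}$. Let $E=E_2\times[-C,C]^{n-2}$ with $C$ large, so that $|E^*|\lesssim\rho$.

Let $S_j$ consist of the points $(s_1,u_2,\ldots,u_n)$ such that $s_1\in T_j$, the pair $(\theta(s),u_2)$ lies in the set in \eqref{EqnProj}, and $|u_l|\le1$ for $l\ge3$. On $S_j$,
\[
e^{\beta\cdot s}\,|\{v:|v|\le1,\ (0,u)+R(s)v\in E\}|=e^{\beta\cdot s}X_{E_2}(\theta(s),u_2)\gtrsim\frac{\rho m_j}{\ell_j|I_j|}\ge\rho\Lambda.
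\]
Moreover,
\[
\int_{S_j}e^{-\beta\cdot s}\,ds_1\,du\gtrsim\frac{\ell_j}{|I_j|}\cdot\frac{|I_j|^2}{m_j}\approx\frac1\Lambda.
\]
Neither bound depends on $j$. Lemma \ref{LemLinear}, with $S=\bigcup S_j$ and $\mu\approx\rho\Lambda$, gives
\[
\lambda|\{\sM\one_A>\lambda\}|\gtrsim J\epsilon^n\rho\gtrsim L|A|,\qquad\lambda\approx\epsilon\rho\Lambda\ge\exp(-e^{CL}).
\]
The last assertion of the proposition holds because $t\to0$ uniformly on $Q_L$. \qed

\section{When $\gamma$ is one-dimensional}
We now prove Theorem \ref{ThmMain}(a). By Lemma \ref{LemOneDim}, $\gamma_t^{-1}(y)=e^{P(t,y)Z}y$, where $P$ is real analytic and $P(0,y)=0$. We may assume $P\not\equiv0$.

The preparation theorem \cite[Theorem 9.1]{SS}, which rests on Galligo's division theorem, gives finitely many multi-indices $\alpha_l$ and analytic germs $c_l$ such that
\begin{equation}\label{EqnPrep}
P(t,y)=\sum_{l=1}^Kc_l(t,y)\,t^{\alpha_l}P_l(y).
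\end{equation}
Here $P_l(y)$ is the Taylor coefficient of $t^{\alpha_l}$ in $P(\cdot,y)$, so we may assume that every $\alpha_l\ne0$. Take $a$ so small that the $c_l(\cdot,y)$ are holomorphic and uniformly bounded on the polydisc $D=\{|t_i|<4a\}$ for $y$ near $0$. Fix a smooth $\chi\ge0$, supported in $|t|<2a$ and equal to $1$ for $|t|\le a$.

\subsection{Push-forward measures}
For a fixed constant $C$, let $\sP$ be the class of holomorphic functions $p$ on $D$ with the following properties: $p$ is real on $D\cap\R^N$, $|p|\le C$, and for some $l$ the Taylor coefficient of $t^{\alpha_l}$ in $p$ has modulus at least $1/4$. In this section $\|p\|$ denotes the supremum of $|p|$ over $\supp\chi$.

\begin{lemma}\label{LemPush}
For $p\in\sP$, the push-forward of $\chi\,dt$ under $p$ has a density $k_p$. There is a $c>0$ such that $\|k_p-k_{\tilde p}\|_1\lesssim\|p-\tilde p\|^c$ for all $p,\tilde p\in\sP$.
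\end{lemma}
\begin{proof}
By Montel's theorem $\sP$ is compact, and it contains no constant function. So the functions $|\nabla p|^2$ satisfy $\sum_{|\alpha|\le M}|\partial^\alpha|\nabla p|^2|\gtrsim1$ on $\supp\chi$, for some fixed $M$. Van der Corput's sublevel set lemma then gives
\[
|\{t\in\supp\chi:|\nabla p(t)|\le\mu\}|\lesssim\mu^{c_1}.
\]
In particular, $k_p$ exists.

For $0<\mu\le1$ let $\chi_\mu=\chi\,\phi(|\nabla p|^2/\mu^2)$, where $\phi$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. For a test function $h$, integration by parts gives
\[
\Big|\int h'(p)\chi_\mu\,dt\Big|=\Big|\int h(p)\operatorname{div}\Big(\frac{\chi_\mu\nabla p}{|\nabla p|^2}\Big)dt\Big|\lesssim\mu^{-2}\|h\|_\infty.
\]
Hence $\|k_p(\cdot+w)-k_p\|_1\lesssim\mu^{c_1}+|w|\mu^{-2}$. For $|w|\le1$, the choice $\mu=|w|^{1/3}$ makes this $O(|w|^{c_2})$.

Mollifying at scale $w$ therefore changes $k_p$ and $k_{\tilde p}$ by $O(w^{c_2})$ in $L^1$. The mollified densities differ in $L^1$ by $O(\|p-\tilde p\|/w)$. Take $w=\|p-\tilde p\|^{1/2}$.
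\end{proof}

\subsection{Proof of Theorem \ref{ThmMain}(a)}
We first restrict to the orbits of $Z$. Fix a small ball $B$ about $0$, and then a small $\sigma_0>0$. We may assume that $e^{-\sigma Z}(\supp\psi)\subset B$ for $|\sigma|\le\sigma_0$. Fix $z\in B$, let $I_0=[-2\sigma_0,2\sigma_0]$, and for $\eta\in I_0$ put
\[
y_\eta=e^{\eta Z}z,\qquad\zeta_t(\eta)=\eta+P(t,y_\eta).
\]
Thus $\gamma_t^{-1}(y_\eta)=y_{\zeta_t(\eta)}$. If $a$ is small, then $1/2\le\zeta_t'\le2$ and $\zeta_t(I_0)\supset[-\sigma_0,\sigma_0]$ for $|t|\le2a$.

For $j\in\N^N$, let $\nu_{j,\eta}$ be the push-forward of $\chi\,dt$ under $t\mapsto\zeta_{2^{-j}t}(\eta)$. For $F$ supported in $I_0$, the measure $\int\nu_{j,\eta}F(\eta)\,d\eta$ has the density
\[
B_jF(\sigma)=\int F(\zeta_{2^{-j}t}^{-1}(\sigma))\,(\zeta_{2^{-j}t}^{-1})'(\sigma)\,\chi(t)\,dt.
\]
With $F(\eta)=|f(y_\eta)|\one_{I_0}(\eta)$, we have $\sM f(y_\sigma)\lesssim\sup_jB_jF(\sigma)$ for $|\sigma|\le\sigma_0$. It suffices to show that $\sup_j|B_j|$ maps $L^1(I_0)$ to $L^{1,\infty}(I_0)$ uniformly in $z$. Indeed, the maps $e^{\sigma Z}$ have Jacobian $\approx1$, so integrating that estimate over $z\in B$ gives the theorem.

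Define
\[
r_j(\eta)=\max_l2^{-j\cdot\alpha_l}|P_l(y_\eta)|.
\]
This function is Lipschitz in $\eta$, uniformly in $j$. By \eqref{EqnPrep}, $\nu_{j,\eta}$ is supported within $Cr_j(\eta)$ of $\eta$. If $r_j(\eta)>0$, it has a density $k_j(\cdot,\eta)$. If $r_j(\eta)=0$, it is a point mass at $\eta$, and we set $k_j(\cdot,\eta)=0$. We will prove that, with $d=|\eta-\tilde\eta|$ and $C_3$ large,
\begin{equation}\label{EqnHormander}
\int_{|\sigma-\eta|>C_3d}\sup_j|k_j(\sigma,\eta)-k_j(\sigma,\tilde\eta)|\,d\sigma\lesssim1.
\end{equation}

This is enough, by the argument of Z\'o \cite{Zo}. We may assume that $\lambda$ exceeds the mean of $|F|$ on $I_0$. Form the Calder\'on--Zygmund decomposition $F=g+\sum b_I$ inside $I_0$ at height $\lambda$. Then $\sup_j|B_jg|\le C\lambda$. By \eqref{EqnHormander}, the integral of $\sup_j|B_jb_I|$ outside a fixed dilate of $I$ is $O(\|b_I\|_1)$. The weak type estimate follows.

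If $C_3$ is large, the only $j$ which contribute to \eqref{EqnHormander} are those for which $r_j(\eta)$ exceeds a large multiple of $d$. For dyadic $r$, let $\mathcal J_r$ be the set of such $j$ with $r/2<r_j(\eta)\le r$. These $j$ also satisfy $r/4\le r_j(\tilde\eta)\le2r$. By \eqref{EqnPrep}, the functions
\[
p_j(t)=r^{-1}P(2^{-j}t,y_\eta),\qquad\tilde p_j(t)=r^{-1}\big(\tilde\eta-\eta+P(2^{-j}t,y_{\tilde\eta})\big)
\]
belong to $\sP$. Moreover $\|p_j-\tilde p_j\|\lesssim d/r$. Put $\Delta_j=k_{p_j}-k_{\tilde p_j}$. After the substitution $\sigma\mapsto\eta+r\sigma$ and summation in $r$, \eqref{EqnHormander} follows from
\begin{equation}\label{EqnChain}
\Big\|\sup_{j\in\mathcal J_r}|\Delta_j|\Big\|_1\lesssim(d/r)^{c/2}.
\end{equation}

The set $\mathcal J_r$ may be infinite, but it has small entropy. By \eqref{EqnPrep}, the pair $(p_j,\tilde p_j)$ is a Lipschitz function of the $N+2K$ numbers
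\[
2^{-j_1},\ldots,2^{-j_N},\qquad r^{-1}2^{-j\cdot\alpha_l}P_l(y_\eta),\qquad r^{-1}2^{-j\cdot\alpha_l}P_l(y_{\tilde\eta}).
\]
As $j$ varies in $\mathcal J_r$, each of these numbers stays bounded and lies in a geometric progression of ratio $2$. So for $i\ge1$ there is a map $\pi_i:\mathcal J_r\to\mathcal J_r$, taking $O(i^{N+2K})$ values, such that
\[
\|p_j-p_{\pi_ij}\|+\|\tilde p_j-\tilde p_{\pi_ij}\|\le2^{-i}.
\]
Choose $i_0\ge1$ with $2^{-i_0}\approx d/r$, and write
\[
\Delta_j=\Delta_{\pi_{i_0}j}+\sum_{i\ge i_0}(\Delta_{\pi_{i+1}j}-\Delta_{\pi_ij}).
\]
Bound the supremum of each term by the sum over its possible values, and apply Lemma \ref{LemPush}. The left side of \eqref{EqnChain} is then
\[
\lesssim\sum_{i\ge i_0}i^{2(N+2K)}2^{-ci}\lesssim(d/r)^{c/2}.
\]
This completes the proof of Theorem \ref{ThmMain}. \qed

\section{A general $L\log\log L$ theorem}\label{SecGeneral}
Analyticity plays no role in this section. Let $\gamma_t$, $|t|\le2^{-j_0}$, be a smooth one-parameter family of diffeomorphisms of $\R^n$. Assume that $\gamma_0$ is the identity and that $\mathrm{Jac}_t=|\det D\gamma_t|\approx1$. Fix $0\le\chi\in C_0^\infty(\{0<|t|<1\})$, and for $j\ge j_0$ put
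\[
A_jf(x)=\int f(\gamma_{2^{-j}t}(x))\chi(t)\,dt.
\]
Let $D_j=\operatorname{diag}(2^{-jd_1},\ldots,2^{-jd_n})$, with all $d_i\ge1$. Let $1=\sum_{l\ge0}\phi_l$ be the usual inhomogeneous Littlewood--Paley partition, and let $P_{j,l}$ be the Fourier multiplier with symbol $\phi_l(D_j\xi)$.

\begin{thm}\label{ThmGeneral}
Suppose that for some $p\in(1,\infty)$, uniformly in $j\ge j_0$ and $l\ge0$,
\begin{gather}
|D_j^{-1}\partial_t\gamma_t(x)|\lesssim2^j\quad\text{for }|t|\le2^{-j},\label{EqnSpeed}\\
\|P_{j,l}A_j^*h\|_p\lesssim2^{-l/p}\|h\|_p.\label{EqnSmooth}
\end{gather}
Then $f\mapsto\sup_{j\ge j_0}A_j|f|$ is of weak type $L\log\log L$.
\end{thm}

It suffices to treat $j_0\le j\le J$, with bounds independent of $J$. Fix an integrable Borel function $f\ge0$, and let $q=p/(p-1)$.

We decompose $f$ by moving its mass along the curves into a container of height $1$, using short distances first. Start with remainder $F=f$ and deposit $G=0$. Perform stages $i=J,J-1,\ldots,j_0$, in this order. In stage $i$, run through an enumeration of the rationals $\tau\in[-2^{-i},2^{-i}]$. At step $\tau$, define $g_{i,\tau}$ and $b_{i,\tau}$ by
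\[
g_{i,\tau}=\min\{1-G,\ (F\circ\gamma_\tau)\,\mathrm{Jac}_\tau\}=(b_{i,\tau}\circ\gamma_\tau)\,\mathrm{Jac}_\tau.
\]
Then replace $F$ by $F-b_{i,\tau}\ge0$, and $G$ by $G+g_{i,\tau}\le1$. At the end of each stage, pass to the monotone limits.

Let $f_i$ be the remainder after stage $i$. Let $b_i=\sum_\tau b_{i,\tau}$, with $b_i=0$ for $i>J$. From now on $G=\sum_{i,\tau}g_{i,\tau}$ is the final deposit, and $\Omega=\{G=1\}$. By construction,
\[
f=f_j+\sum_{i\ge j}b_i,\qquad|\Omega|\le\|G\|_1=\sum_i\|b_i\|_1\le\|f\|_1.
\]

\begin{lemma}\label{LemVanish}
For each $|\tau|\le2^{-j}$, we have $f_j\circ\gamma_\tau=0$ almost everywhere outside $\Omega$.
\end{lemma}
\begin{proof}
Let $\tau$ be rational and $x\notin\Omega$. The minimum defining $g_{j,\tau}(x)$ was not attained by its first entry, since otherwise $G(x)=1$. So that step removed all the remaining mass at $\gamma_\tau(x)$. The general case follows because $\tau\mapsto f_j\circ\gamma_\tau$ is continuous in $L^1$.
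\end{proof}

For integers $s\ge0$, put
\[
H_s=2^{2^{s/(2p)}},\qquad b_i^s=b_i\one_{\{f\le H_s\}},\qquad g_i^s=\sum_\tau g_{i,\tau}\one_{\{f\circ\gamma_\tau\le H_s\}}.
\]

\begin{lemma}\label{LemCancel}
Assume \eqref{EqnSpeed}. Let $i=j+s$, and let $u\in L^p$ have Fourier support in $\{|D_j\xi|\le2^{l+1}\}$. Then
\[
\Big|\int(b_i^s-g_i^s)u\Big|\lesssim\min\{2^{(l-s)/p},H_s^{1/p}\}\,\|u\|_p\,\|b_i\|_1^{1/q}.
\]
\end{lemma}
\begin{proof}
We have $g_i^s\le1$ and $b_i^s\le H_s$, and both functions have integral at most $\|b_i\|_1$. Thus
\[
\|g_i^s\|_q\le\|b_i\|_1^{1/q},\qquad\|b_i^s\|_q\le H_s^{1/p}\|b_i\|_1^{1/q}.
\]
H\"older's inequality gives the second bound. For the first, put $w_\tau=u\circ\gamma_\tau-u$. Changing variables in each term,
\[
\Big|\int(b_i^s-g_i^s)u\Big|=\Big|\sum_\tau\int g_{i,\tau}\one_{\{f\circ\gamma_\tau\le H_s\}}w_\tau\Big|\le\|g_i^s\|_q\,\Big\|\sup_{|\tau|\le2^{-i}}|w_\tau|\Big\|_p.
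\]
Now $w_0=0$ and $\|w_\tau\|_p\lesssim\|u\|_p$. By \eqref{EqnSpeed} and Bernstein's inequality, $\|\partial_\tau w_\tau\|_p\lesssim2^{j+l}\|u\|_p$. Therefore
\[
\Big\|\sup_{|\tau|\le2^{-i}}|w_\tau|\Big\|_p^p\le p\int_{-2^{-i}}^{2^{-i}}\|w_\tau\|_p^{p-1}\|\partial_\tau w_\tau\|_p\,d\tau\lesssim2^{l-s}\|u\|_p^p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmGeneral}]
By Lemma \ref{LemVanish}, almost everywhere outside $\Omega$,
\begin{equation}\label{EqnThree}
A_jf=\sum_{s\ge0}A_jg^s_{j+s}+\sum_{s\ge0}A_j(b_{j+s}-b^s_{j+s})+\sum_{s\ge0}A_j(b^s_{j+s}-g^s_{j+s}).
\end{equation}
The first sum is at most $A_jG\le\|\chi\|_1$. For the second we use the $L^1$ boundedness of $A_j$ and the estimate
\begin{equation}\label{EqnHigh}
\sum_{s,j}\|b_{j+s}-b^s_{j+s}\|_1\le\sum_s\int_{\{f>H_s\}}f\lesssim\int\Phi_0(f).
\end{equation}

For the third, apply Lemma \ref{LemCancel} to $u=P_{j,l}A_j^*h$ and use \eqref{EqnSmooth}. We have
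\begin{equation}\label{EqnSumL}
\sum_{l\ge0}\min\{2^{-s/p},(2^{-l}H_s)^{1/p}\}\lesssim(s+\log_2H_s)2^{-s/p}\lesssim2^{-s/(2p)}.
\end{equation}
By duality, it follows that $\|A_j(b^s_{j+s}-g^s_{j+s})\|_q\lesssim2^{-s/(2p)}\|b_{j+s}\|_1^{1/q}$. Bounding the supremum over $j$ by an $\ell^q$ norm, we get
\[
\Big\|\sum_s\sup_j|A_j(b^s_{j+s}-g^s_{j+s})|\Big\|_q\lesssim\|f\|_1^{1/q}.
\]
Chebyshev's inequality and the bound for $|\Omega|$ now give
\[
|\{\sup_jA_jf>\|\chi\|_1+2\}|\lesssim\int\Phi_0(f).
\]
Applying this to multiples of $f$ proves the theorem.
\end{proof}

\section{Reduction to the general theorem}
We use the following result of Ko, Lee, and Oh \cite[Theorem 1.1 and its quantitative form in Section 4]{KLO}.

\begin{thm}[\cite{KLO}]\label{ThmKLO}
Let $n\ge3$ and $2(n-1)<p<\infty$. Let $\Gamma$ be a smooth curve in $\R^n$, defined on a compact interval $I$, with $\det(\Gamma',\ldots,\Gamma^{(n)})\ne0$. Let $\chi$ be smooth and supported in the interior of $I$. Then
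\[
\Big\|\phi_l(D)\int h(\cdot-\Gamma(t))\chi(t)\,dt\Big\|_p\le C2^{-l/p}\|h\|_p.
\]
The constant depends on $\Gamma$ only through upper bounds for finitely many derivatives and a lower bound for the modulus of the determinant.
\end{thm}

For $n\le2$ the same statement holds with $p=2$, by van der Corput's lemma and Plancherel's theorem.

\subsection{Maximal functions (Theorem \ref{ThmUpper})}
Take $\chi\ge1$ on $1/4\le|t|\le1/2$. For any fixed large $j_0$,
\[
\sM f(x)\lesssim\psi(x)\sup_{j\ge j_0}A_j|f|(x)+\psi(x)\int_{|t|<a}|f(\gamma_t(x))|\,dt.
\]
The last term is bounded on $L^1$. So we need only check the hypotheses of Theorem \ref{ThmGeneral} for large $j$.

\emph{Case (a).} By Fubini's theorem, we may assume that the image of $\Gamma$ spans $\R^n$. After a linear change of variables,
\[
\Gamma_i(t)=t^{d_i}(1+O(t)),\qquad1\le d_1<\cdots<d_n.
\]
These exponents define $D_j$, and \eqref{EqnSpeed} is immediate. The curves $D_j^{-1}\Gamma(2^{-j}t)$ converge in $C^\infty([-1,1])$ to $(t^{d_1},\ldots,t^{d_n})$. For this limit curve, the determinant in Theorem \ref{ThmKLO} is a nonzero monomial. Thus Theorem \ref{ThmKLO} applies uniformly for large $j$ on each half of $\supp\chi$. Rescaling gives \eqref{EqnSmooth}, with some $p\ge2$.

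\emph{Case (b).} By Theorem \ref{ThmMain}(a), we may assume that $\gamma$ is not one-dimensional. Write $V(t,y)=\sum_{i\ge1}t^{i-1}Y_i(y)$. Let $d_1$ be the least index with $Y_{d_1}\not\equiv0$, and let $d_2$ be the least index with $Y_{d_1}\wedge Y_{d_2}\not\equiv0$. The exceptional set is $\{Y_{d_1}\wedge Y_{d_2}=0\}$.

By compactness of $\supp\psi$, it is enough to work near one point $y_0$ outside this set. In local coordinates in which $Y_{d_1}=\partial_1$,
\[
V(t,y)=t^{d_1-1}u(t,y)\partial_1+t^{d_2-1}v(t,y)\partial_2,\qquad u(0,y)=1,\quad v(0,y_0)\ne0.
\]
Modify $u$ and $v$ away from $y_0$, so that they are defined for all $y\in\R^2$, have bounded derivatives of all orders, and satisfy $u(0,y)=1$ and $|v(0,y)|\approx1$. Solving $\partial_t\gamma_t=V(t,\gamma_t)$ gives global diffeomorphisms with Jacobian $\approx1$. They agree with the original ones near $y_0$ for small $t$, and they satisfy \eqref{EqnSpeed}.

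On the unit ball about any point $x_0$, smooth dependence for ODEs gives
\[
D_j^{-1}\gamma_{2^{-j}t}(D_jx)=x+\Big(\frac{t^{d_1}}{d_1},\,v(0,D_jx_0)\frac{t^{d_2}}{d_2}\Big)+O(2^{-j}).
\]
This holds in every $C^M$ norm, uniformly in $x_0$. The model curve has nonzero curvature on $\supp\chi$. So, for large $j$, the rescaled operators $A_j$ and their adjoints are Radon transforms with uniformly smooth data and with rotational curvature bounded below.

Such operators in the plane map $L^2$ to the Sobolev space $L^2_{1/2}$ locally, with uniform bounds \cite[Chapter XI, \S3]{St}. They move supports by $O(1)$, so the local estimates can be summed over unit balls. This gives \eqref{EqnSmooth} with $p=2$. \qed

\subsection{Hilbert transforms (Theorem \ref{ThmHilbert})}
We keep the normalization of case (a). Write $1/t=\sum_j2^j\varsigma(2^jt)$, where $\varsigma\in C_0^\infty(\{0<|t|<1\})$ is odd. Define $T_j$ in the same way as $A_j$, with $\varsigma$ in place of $\chi$. Then $\sH-\sum_{j\ge j_0}T_j$ is bounded on $L^1$.

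The multiplier of $T_j$ is $O(\min\{|D_j\xi|,|D_j\xi|^{-1/n}\})$. Hence the series converges strongly on $L^2$, and it suffices to estimate its partial sums uniformly, for $f\ge0$. These multiplier bounds also imply that
\[
T_\sharp h=\sup_i\Big|\sum_{j_0\le j\le i}T_j^*h\Big|
\]
is bounded on $L^2$; see \cite{DR}.

Sum \eqref{EqnThree} over $j$, with $T_j$ in place of $A_j$. The second term is controlled in $L^1$ by \eqref{EqnHigh}. Pairing the first term with $h\in L^2$ gives
\[
\Big|\sum_{i,\tau}\int g_{i,\tau}(x)\sum_{\substack{j_0\le j\le i\\H_{i-j}\ge f(\gamma_\tau(x))}}T_j^*h(x)\,dx\Big|\le\int G\,T_\sharp h\lesssim\|f\|_1^{1/2}\|h\|_2,
\]
because the inner sum runs over an initial segment of indices.

For the third term, we claim that
\begin{equation}\label{EqnLP}
\sum_j\|P_{j,l}T_j^*h\|_p^p\lesssim2^{-l}\|h\|_p^p.
\end{equation}
For $l\ge1$, Theorem \ref{ThmKLO} bounds the $j$th summand by $C2^{-l}\|\widetilde P_{j,l}h\|_p^p$, where $\widetilde P_{j,l}$ is a slightly wider projection. For fixed $l$, the symbols of these projections have bounded overlap. Interpolating between $p=2$ and $p=\infty$ gives $\sum_j\|\widetilde P_{j,l}h\|_p^p\lesssim\|h\|_p^p$. For $l=0$, the same interpolation applies directly to the operators $P_{j,0}T_j^*$, whose multipliers are square summable. This proves \eqref{EqnLP}.

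Now combine Lemma \ref{LemCancel}, H\"older's inequality in $j$, \eqref{EqnLP}, and \eqref{EqnSumL}. The result is
\[
\Big\|\sum_jT_j(b^s_{j+s}-g^s_{j+s})\Big\|_q\lesssim2^{-s/(2p)}\|f\|_1^{1/q}.
\]
Summing in $s$ and applying Chebyshev's inequality to the three terms proves the upper bound.

For the lower bound, use the set $A$ and the points $x=\Xi(s,u)$ from Section \ref{SecLower}. Since $\Gamma'(0)\ne0$, the curve is bi-Lipschitz on $[-a,a]$. So $x+\Gamma(t)\in A$ forces $t=e^{-s}+O(\epsilon)$, which is positive if $C_1$ is large. Hence $\sH\one_A(x)$ is at least the left side of \eqref{EqnSlice} with $f=\one_A$. That is the quantity which was bounded below in Lemma \ref{LemLinear}. Thus \eqref{EqnLower} holds for $\sH$, and the conclusion follows as for $\sM$. \qed

\subsection{Differentiation (Corollary \ref{CorDiff})}
Part (a) holds for continuous $f$. It extends to all $f$ with $\Phi_0(|f|)$ locally integrable by Theorem \ref{ThmUpper} and the usual approximation argument. In the plane, we exhaust the complement of the exceptional set, which is a null set, by compact sets.

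For (b) we use random translations, as in \cite{St2}. For each integer $\nu\ge1$, apply Proposition \ref{PropLower} with $L$ large, translate $y$ to $0$, and put $f_\nu=\nu\lambda^{-1}\one_A$. We obtain a set $S_\nu\subset[-\frac12,\frac12]^n$ with $|S_\nu|\gtrsim L|A|/\lambda$. At each point of $S_\nu$, some average of $f_\nu$ of radius at most $1/\nu$ exceeds $c\nu$.

Since $\lambda\ge\exp(-e^{CL})$, the hypothesis on $\Phi$ gives $\lambda\Phi(\nu/\lambda)=o(L)$ as $L\to\infty$. So we can choose $L$ such that $\int\Phi(f_\nu)\le2^{-\nu}|S_\nu|$.

For each $\nu$, translate the pair $(f_\nu,S_\nu)$ by $\lceil1/|S_\nu|\rceil$ independent random vectors, uniformly distributed in $[-2,2]^n$. A given $x\in[-1,1]^n$ lies in one of the translates of $S_\nu$ with probability at least $c>0$, independently in $\nu$. By the Borel--Cantelli lemma and Fubini's theorem, for some choice of the translations almost every such $x$ is covered for infinitely many $\nu$.

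Let $f$ be the supremum of all the translated functions. Then $\int\Phi(f)\le\sum_\nu2^{1-\nu}<\infty$, and the averages of $f$ have upper limit $+\infty$ at these points. \qed

\section{A remark on what remains}\label{SecClosing}
Theorem \ref{ThmMain} settles the weak type $(1,1)$ question for all the operators \eqref{EqnM}. When weak type $(1,1)$ fails, we have identified the optimal Orlicz class only in the cases covered by Theorem \ref{ThmUpper}. We have not proved an $L\log\log L$ estimate for variable curves when $n\ge3$, or uniformly up to the exceptional set when $n=2$. The decomposition of Section \ref{SecGeneral} makes sense for any family of curves; what is missing in those cases is a suitable substitute for \eqref{EqnSmooth}. For $N\ge2$ and $\gamma$ not one-dimensional, we have proved only lower bounds.

\end{document}
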